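\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of eigenfunctions]{The optimal growth rate of eigenfunctions in the absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how badly the Schr\"odinger conjecture can fail for ergodic potentials. Given any subpolynomial rate, we construct limit-periodic Schr\"odinger operators, on $\Z$ and on $\R$, with purely absolutely continuous spectrum such that, at almost every energy in the spectrum, every nonzero solution exceeds this rate infinitely often. These potentials are dense among the limit-periodic ones. No polynomial rate can occur.
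\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size of the solutions of $H_Vu=Eu$ at energies in the absolutely continuous spectrum. Here $V$ is a bounded real function on $\X=\Z$ or $\X=\R$, and
\[
 H_Vu(x)=u(x+1)+u(x-1)+V(x)u(x)
 \quad\text{or}\quad H_Vu=-u''+Vu,
\]
respectively. The \emph{Schr\"odinger conjecture} asserted that all solutions are bounded for almost every $E$ in the essential support of the absolutely continuous spectrum; see \cite{bjlp,dam} for its history. Maslov, Molchanov and Gordon \cite{mmg} showed that this fails if unbounded potentials are allowed. It holds for analytic potentials with one frequency \cite{afk}.

Avila \cite{av} disproved the conjecture with two bounded ergodic examples. The one on $\Z$ is almost periodic, and has unbounded solutions on a subset of positive measure of the absolutely continuous spectrum. The one on $\R$ has purely absolutely continuous spectrum and unbounded solutions at almost every energy of it, but it is not almost periodic. These theorems give no rate of growth.

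In the other direction, consider an ergodic family $V_\omega$ with Lyapunov exponent $L(E)$. By Kotani theory \cite{kot,sim}, the essential support of the absolutely continuous spectrum is almost surely
\[
 \mathcal Z=\{E\in\R:\ L(E)=0\}.
\]
The solutions found by Deift and Simon \cite{ds}, together with the ergodic theorem, give $u(x)=o(|x|^{1/2})$ for almost every $\omega$ and $E\in\mathcal Z$. This leaves the question of which bound, between $O(1)$ and $o(|x|^{1/2})$, should replace the conjecture. One may also ask whether the conjecture survives for almost periodic potentials with purely absolutely continuous spectrum, or for almost periodic potentials on $\R$. We answer these questions.

A potential is \emph{limit-periodic} if it is a uniform limit of continuous periodic ones. Its \emph{hull} is the closure of its translates in the supremum norm. By a \emph{rate} we mean a nondecreasing function $g:[0,\infty)\to[1,\infty)$.

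\begin{theorem}\label{thm:main}
 Let $\X=\Z$ or $\R$, and let $g$ be a rate with
 \begin{equation}\label{eq:subpoly}
  \liminf_{t\to\infty}\frac{\log g(t)}{\log t}=0.
 \end{equation}
 For a dense set of limit-periodic $V$, every $W$ in the hull of $V$ has the following properties.
 \begin{enumerate}
 \item[(a)] The spectrum of $H_W$ is purely absolutely continuous.
 \item[(b)] For Lebesgue almost every $E\in\sigma(H_W)$, every nonzero solution of $H_Wu=Eu$ satisfies
 \[
  \limsup_{x\to+\infty}\frac{|u(x)|}{g(|x|)}
  =\limsup_{x\to-\infty}\frac{|u(x)|}{g(|x|)}=\infty .
 \]
 \end{enumerate}
 If $\X=\R$, these $V$ can be taken smooth with all derivatives bounded.
\end{theorem}

For instance, $g(t)$ may grow like $\exp(\log t/\log\log\log t)$. Condition \eqref{eq:subpoly} is exactly the right one.

\begin{corollary}\label{cor:main}
 For a rate $g$ the following are equivalent.
 \begin{enumerate}
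 \item[(1)] For every bounded ergodic family on $\X$, almost every $\omega$ and almost every $E\in\mathcal Z$, all solutions of $H_{V_\omega}u=Eu$ are $O(g(|x|))$.
 \item[(2)] There is $c>0$ with $g(t)\ge t^c$ for all large $t$.
 \end{enumerate}
\end{corollary}

\begin{proof}
 If (2) fails, then \eqref{eq:subpoly} holds. Take $V$ from Theorem~\ref{thm:main} and give its hull the Haar measure. By (a), the set $\mathcal Z\subseteq\sigma(H_V)$ has positive measure, so (b) contradicts (1). That (2) implies (1) follows from Kotani's theorem and Theorem~\ref{thm:upper}, both stated in the next section.
\end{proof}

The proof of Theorem~\ref{thm:main} is by periodic approximation. The building block is a finite piece of the Wigner--von Neumann potential $\delta\cos(2n\theta)/n$, see \cite{vnw}, taken on both sides of $n=0$. At the resonant energy its left half amplifies solutions by a power of its length. Since $1/n$ is odd, the right half undoes this. The main point is that the cancellation is accurate to $O(\delta)$ uniformly in the energy and in the length. So the amplification can be made arbitrarily large at a fixed cost in spectrum.

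Several other ingredients come from earlier work. Combining resonant pieces tuned to different energies goes back to Naboko \cite{nab}. We switch the blocks on and off by slow deformation, as Avila does in \cite{av}, using a conjugation from \cite{fk}. Absolute continuity is obtained from the convergence of spectral densities, as in Avron and Simon \cite{as}. Repeating a block once in order to exclude an exceptional direction is a device also used in \cite[Section~4]{gk}.

\section{Periodic potentials and further results}

We first fix notation that covers both choices of $\X$. The facts recalled here are standard; see \cite{rem1,rem2,te1,te2}.

To a solution $u$ we attach the column vector $U(x)=(u(x),u(x-1))$ if $\X=\Z$, and $U(x)=(u'(x),u(x))$ if $\X=\R$. The transfer matrices are defined by
\[
 U(y)=A_V(E;y,x)\,U(x).
\]
For real $E$ they lie in $SL(2,\R)$, so they act on the upper half-plane $\HH$ as isometries of the hyperbolic distance $d$. We have
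\begin{equation}\label{eq:normdist}
 2\log\|A\|=d(Ai,i),\qquad A\in SL(2,\R).
\end{equation}
The hyperbolic distance in the unit disc is also denoted by $d$.

For $z\in\HH$, consider the two Weyl solutions of $H_Vu=zu$, square integrable at $+\infty$ and at $-\infty$. For one of them the ratio $U_1(x)/U_2(x)$ lies in $\HH$, and we call it $m_x(z)$. For the other it lies in $-\HH$, and we call it $\tilde m_x(z)$. The trace of the Weyl matrix at $x$ is
\[
 F^V_x=\frac{1+m_x\tilde m_x}{\tilde m_x-m_x},\qquad
 \im F_x^V(z)=\int\im\frac1{E-z}\,d\mu_x^V(E),
\]
and $\mu^V_x$ is a maximal spectral measure of $H_V$.

For fixed $z$, the numbers $m_0(z)$ and $\tilde m_0(z)$ are weak-$*$ continuous functions of $V$ on each ball of $L^\infty(\X)$. These balls are compact and translation invariant. Hence $m_x(z)$ and $-\tilde m_x(z)$ stay in a compact subset of $\HH$ as $x$ varies, and
\begin{equation}\label{eq:Fcont}
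 \sup_x|F^{\hat V}_x(z)-F^V_x(z)|\to0\quad\text{as}\quad\|\hat V-V\|_\infty\to0 .
\end{equation}
We measure sets of energies both by Lebesgue measure $|\cdot|$ and by the finite measure $d\nu=dE/(1+E^2)$.

Suppose that $V$ has period $p$, and let $\Delta(E)$ be the trace of $A_V(E;p,0)$. Floquet theory gives the following.
\begin{enumerate}
\item[(1)] The spectrum is $\{|\Delta|\le2\}$. It differs from $\{0<|\Delta|<2\}$ by a discrete set, and $\Delta'\ne0$ wherever $|\Delta|<2$.
\item[(2)] If $|\Delta(E)|<2$, then $A_V(E;x+p,x)$ has a unique fixed point $m_x(E)\in\HH$, and $m_y(E)=A_V(E;y,x)m_x(E)$.
\item[(3)] The measure $\mu_x^V$ is absolutely continuous. Its density is
\begin{equation}\label{eq:density}
 f^V_x(E)=\frac1\pi\cosh d(m_x(E),i)
\end{equation}
where $|\Delta|<2$, and zero elsewhere. In particular $\int f_x^V\,d\nu=\im F_x^V(i)$.
\end{enumerate}

A bounded potential is \emph{reflectionless} on a Borel set $Z\subseteq\R$ if
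\[
 m_x(E+i0)=\overline{\tilde m_x(E+i0)}\quad\text{for almost every }E\in Z.
\]
This does not depend on $x$. Kotani's theorem \cite{kot,sim} says that in a bounded ergodic family almost every $V_\omega$ is reflectionless on $\mathcal Z$. The next statement is the easy half of Corollary~\ref{cor:main}. We include it to show that Theorem~\ref{thm:main} cannot be improved.

\begin{theorem}\label{thm:upper}
 Let $V$ be bounded and reflectionless on $Z$, and let $E$ be a Lebesgue density point of $Z$. Then
 \[
  \sup_{|y-x|\le t}\log\|A_V(E;y,x)\|=o(\log t)\quad\text{as }t\to\infty.
 \]
\end{theorem}

Theorem~\ref{thm:main} also limits what can be true on average.

\begin{remark}
 Let $\X=\Z$, and let $\varphi\geq 0$ be nondecreasing with $\varphi(r)/r^k\to\infty$ for every $k$. Apply Theorem~\ref{thm:main} with $g(t)$ the least positive integer $r$ such that $\varphi(r)\ge t^2$. For the solutions in (b), the means $\frac1n\sum_{x=1}^n\varphi(|u(x)|)$ are then unbounded.
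\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

The potential is obtained by iterating the following step.

\begin{proposition}\label{prop:step}
 Let $V$ be continuous and $p$-periodic, let $\eps>0$, and let $k\ge1$. There is $c>0$ such that for every sufficiently large $t$ there are a potential $\hat V$, with a period $\hat p\in p\Z$, and a bounded Borel set $G$ with the following properties.
 \begin{enumerate}
 \item[(i)] $\|\hat V-V\|_\infty\le\eps$. If $\X=\R$, then $\hat V-V$ is smooth and its first $k$ derivatives obey the same bound.
 \item[(ii)] $\nu(\sigma(H_V)\setminus G)\le\eps$.
 \item[(iii)] $\int|f_x^{\hat V}-f_x^V|\,d\nu\le\eps$ for every $x$.
 \item[(iv)] Let $E\in G$, and let $u$ be a real solution of $H_{\hat V}u=Eu$. For every $x$ we have $f_x^{\hat V}(E)>0$, and every closed interval of length $t$ contains a point $y\in\X$ with
 \[
  |U(y)|\ge t^c\,f_x^{\hat V}(E)^{-1/2}\,|U(x)| .
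 \]
 \end{enumerate}
\end{proposition}

We first derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Let $V_0$ be periodic, and smooth if $\X=\R$. Such potentials are dense among the limit-periodic ones. Let $0<\eps_0<1$. We define $\eps_k$, $t_k$, $V_k$ and $G_k$ for $k\ge1$ by induction. Choose $\eps_k\le\eps_{k-1}/2$ so small that
 \begin{equation}\label{eq:nbhd}
  \nu\{E:\ 0<\dist(E,\sigma(H_{V_{k-1}}))\le2\eps_k\}\le2^{-k}
 \end{equation}
 and, if $k\ge2$,
 \begin{equation}\label{eq:freeze}
  \|A_{V'}(E;y,x)-A_{V_{k-1}}(E;y,x)\|\le1
 \end{equation}
 whenever $\|V'-V_{k-1}\|_\infty\le2\eps_k$, $E\in G_{k-1}$ and $|y-x|\le t_{k-1}$. Apply Proposition~\ref{prop:step} to $V_{k-1}$, $\eps_k$ and $k$, and call the exponent $c_k$. By \eqref{eq:subpoly}, there is an admissible $t=t_k$ with
 \begin{equation}\label{eq:tk}
  t_k^{c_k}\ge k\,g(t_k+1).
 \end{equation}
 Let $V_k$, $p_k$ and $G_k$ be the resulting potential, period and set.

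 By (i), the limit $V=\lim V_k$ exists and $\|V-V_{k-1}\|_\infty\le2\eps_k$. In particular $\|V-V_0\|_\infty\le\eps_0$. If $\X=\R$, all derivatives converge uniformly too.

 Let $W=\lim_j V(\cdot+s_j)$ lie in the hull. After passing to a subsequence, $s_j$ converges modulo $p_k$ to some $x_k$, for every $k$. Then $x_k\equiv x_{k-1}$ modulo $p_{k-1}$, and $W_k=V_k(\cdot+x_k)$ satisfies $\|W-W_{k-1}\|_\infty\le2\eps_k$. Put $f_k=f_0^{W_k}$. Property (iii) at the point $x_k$ gives
 \begin{equation}\label{eq:summable}
  \sum_k\int|f_k-f_{k-1}|\,d\nu<\infty.
 \end{equation}
 So $f_k$ converges in $L^1(\nu)$ to some $f$. Since $F_0^{W_k}\to F_0^W$ pointwise on $\HH$, we get $d\mu_0^W=f\,dE$. This proves (a).

 By (ii) and \eqref{eq:nbhd}, we have $\nu(\sigma(H_W)\setminus G_k)\le2^{-k}+\eps_k$. Hence almost every $E\in\sigma(H_W)$ lies in $G_k$ for all large $k$. By \eqref{eq:summable}, we may also assume that $C_E=\sup_kf_k(E)$ is finite.

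 Fix such an $E$ and a nonzero solution $u$ of $H_Wu=Eu$. It suffices to treat real $u$ with $|U(0)|=1$. Apply (iv) to the solution for $W_k$ with the same initial vector, and use \eqref{eq:freeze} and \eqref{eq:tk}. For large $k$, each of the intervals $[0,t_k]$ and $[-t_k,0]$ then contains a point $y$ with
 \[
  |U(y)|\ge C_E^{-1/2}\,k\,g(t_k+1)-1 .
 \]
 Finally, $|U(y)|\le C\sup_{[y-1,y]\cap\X}|u|$ with $C$ independent of $y$. This is clear on $\Z$, and on $\R$ it follows from $u''=(W-E)u$. As $g$ is nondecreasing and $u$ is locally bounded, (b) follows.
\end{proof}

The rest of this section proves Proposition~\ref{prop:step}. We set up coordinates and study a single block in Subsection~\ref{sub:block}, switch it on and off in Subsection~\ref{sub:slow}, and assemble $\hat V$ in Subsection~\ref{sub:assemble}.

\subsection{A block that undoes its own growth}\label{sub:block}

Choose a finite disjoint union $K$ of compact intervals in $\{0<|\Delta|<2\}$ such that
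\begin{equation}\label{eq:K}
 \nu(\sigma(H_V)\setminus K)\le\frac\eps8,\qquad
 \sup_x\int_{\R\setminus K}f_x^V\,d\nu\le\frac\eps8 .
\end{equation}
For $\X=\R$ the second condition can be met by Dini's theorem. Indeed, the integral equals $\im F_x^V(i)-\int_Kf_x^V\,d\nu$, which is continuous and periodic in $x$.

For $E\in K$, put
\[
 B=\begin{pmatrix}1&-m_0(E)\\1&-\overline{m_0(E)}\end{pmatrix},\qquad
 D_\phi=\begin{pmatrix}e^{i\phi}&0\\0&e^{-i\phi}\end{pmatrix}.
\]
As a M\"obius map, $B$ sends $\HH$ to the unit disc and $m_0(E)$ to $0$. It conjugates $SL(2,\R)$ to $SU(1,1)$, and it maps real vectors to vectors whose two entries are complex conjugates. We have
\[
 BA_V(E;p,0)B^{-1}=D_\kappa,\qquad 2\cos\kappa=\Delta(E).
\]
On $K$ the function $\kappa=\kappa(E)\in(-\pi,\pi)$ is smooth with nonzero derivative, and $\dist(\kappa,\frac\pi2\Z)\ge\eta$ for some $\eta>0$. A change of variables therefore gives
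\begin{equation}\label{eq:measure}
 |\{E\in K:\ |\sin(j\kappa(E)-\beta)|\le r\}|\le Cr
\end{equation}
for all integers $j\ge1$, all real $\beta$ and all $r>0$.

We perturb $V$ on each cell $[np,(n+1)p)$ by a multiple of $\chi(\cdot-np)$, where $\chi$ is a fixed function supported in $[0,p)$. In our coordinates, a cell with coefficient $w$ has transfer matrix
\[
 \Psi(w)=BA_{V+w\chi}(E;p,0)B^{-1}=D_\kappa\bigl(I+wX+O(w^2)\bigr),\qquad
 X=\begin{pmatrix}ia&b\\\bar b&-ia\end{pmatrix},
\]
with $a$ real.

We need $b\ne0$ on $K$. A matrix of this form with rank one has $|b|=|a|\neq0$. If $\X=\Z$, let $\chi$ be the indicator of $\{0\}$; then $X$ has rank one. If $\X=\R$, then
\[
 B^{-1}XB=\int\chi(y)\,A_V(E;y,0)^{-1}\begin{pmatrix}0&1\\0&0\end{pmatrix}A_V(E;y,0)\,dy .
\]
Take $0\le\chi\in C_c^\infty(0,p)$ with integral one and support close to $0$. The right side is then as close as we wish to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, uniformly on $K$, so again $b\neq0$. After multiplying $B$ on the left by a suitable $D_\phi$, we may assume in both cases that $b$ is real and $b\ge b_0>0$ on $K$.

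From now on, $C$ and the constants in $O(\cdot)$ depend only on $V$, $K$ and $\chi$. The parameter $\delta>0$ is small in terms of these data. Constants that also depend on $\delta$ are written $C_\delta$.

Let $M\ge2$ be an integer, and put $N=M^2$ and $\ell=2N+1$. Let $q_n=1/n$ for $M\le|n|\le N$, and $q_n=0$ for $|n|<M$. The \emph{block} with frequency $\theta\in\kappa(K)$ and amplitude $s\in[0,1]$ consists of $\ell$ consecutive cells with coefficients
\[
 w_n=2s\delta\,q_n\cos(2n\theta),\qquad -N\le n\le N.
\]
For $-N\le j\le j'\le N+1$, write
\[
 T_{j',j}=\Psi(w_{j'-1})\cdots\Psi(w_j),\qquad T=T_{N+1,-N}.
\]
The \emph{detuning} $\xi=\xi(\theta,E)$ is an element of least modulus in $\{2\theta-2\kappa,-2\theta-2\kappa\}+2\pi\Z$.

\begin{lemma}\label{lem:block}
 For all $E\in K$ and all $M$, $\theta$, $s$, the following hold.
 \begin{enumerate}
 \item[(a)] $\|T-D_{\ell\kappa}\|\le C\delta$.
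 \item[(b)] If $|\xi|>1/M$, then $\|T_{j',j}-D_{(j'-j)\kappa}\|\le C\delta$ for all $j\le j'$.
 \item[(c)] If $|\xi|\le1/N$ and $s=1$, then $\|T_{0,-N}\|\ge\frac12M^{b_0\delta}$.
 \item[(d)] $\|\partial_sT\|\le M$ and $\|\partial_s^2T\|\le M$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Since $w_n$ is even in $\theta$, we may assume that $\xi\equiv2\theta-2\kappa$ modulo $2\pi$. Define $P_n$ by $I+P_n=D_{-(n+1)\kappa}\Psi(w_n)D_{n\kappa}$, so that
 \[
  Y_{j',j}:=(I+P_{j'-1})\cdots(I+P_j)=D_{-j'\kappa}T_{j',j}D_{j\kappa}.
 \]
 Put $\gamma=sb\delta$. We may assume that $\gamma\le1/4$. Then $P_n=L_n+O(\delta^2q_n^2)$, where
 \begin{equation}\label{eq:linear}
  L_n=w_nD_{-n\kappa}XD_{n\kappa}
  =\gamma q_n\begin{pmatrix}0&e^{in\xi}\\e^{-in\xi}&0\end{pmatrix}+\delta q_n\Omega_n .
 \end{equation}
 Here $\Omega_n$ is a trigonometric polynomial in $n$ with bounded matrix coefficients and frequencies $\pm2\theta$ and $\pm2(\theta+\kappa)$. These frequencies have distance at least $2\eta$ from $2\pi\Z$. For the second pair, this follows from $\dist(4\theta,2\pi\Z)\ge4\eta$ and the minimality of $|\xi|$.

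 We use two elementary facts. Summation by parts gives
 \begin{equation}\label{eq:abel}
  \Bigl|\sum_{n=j}^{j'}\frac{e^{in\beta}}n\Bigr|\le\frac C{j\dist(\beta,2\pi\Z)},\qquad 1\le j\le j'.
 \end{equation}
 Next, suppose that $S_n$ are invertible matrices with
 \begin{equation}\label{eq:approx}
  \sum_{n=j}^{j'-1}\|S_{n+1}^{-1}(I+P_n)S_n-I\|\le C\delta .
 \end{equation}
 Then $Y_{j',j}=S_{j'}(I+O(\delta))S_j^{-1}$.

 Let $R$ be the least integer in $[M,N]$ with $R|\xi|>1$. If there is none, let $R=N+1$.

 \emph{The outer ranges $R\le|n|\le N$.} Here all terms of \eqref{eq:linear} oscillate, and we use the transformation of Harris and Lutz \cite{hl}. For $R\le n\le N+1$, let $Q_n=-\sum_{j=n}^NL_j$. By \eqref{eq:abel},
 \[
  \|Q_n\|\le \frac{C\delta}{n|\xi|}\le C\delta .
 \]
 Moreover,
 \[
  (I+P_n)(I+Q_n)-(I+Q_{n+1})=P_nQ_n+P_n-L_n=O\Bigl(\frac{\delta^2}{n^2|\xi|}\Bigr).
 \]
 Since $R|\xi|>1$, these errors add up to $O(\delta^2)$, so \eqref{eq:approx} holds with $S_n=I+Q_n$. Thus every product of consecutive factors $I+P_n$ with $R\le n\le N$ equals $I+O(\delta)$. The same holds for $-N\le n\le-R$, with $Q_n=\sum_{j=-N}^{n-1}L_j$.

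 If $R=M$, then $P_n=0$ for all remaining $n$. This proves (b), and it proves (a) in this case.

 \emph{The inner range $|n|<R$.} Suppose now that $R>M$. Then $(R-1)|\xi|\le1$, so $R|\xi|\le2$. For $-R<n\le R$, put
 \[
  \lambda_n=\sum_{j=-R+1}^{n-1}q_j,\qquad
  Q_n=\delta\sum_{j=-R+1}^{n-1}q_j\Omega_j,\qquad
  S_n=(I+Q_n)\,e^{\gamma\lambda_n\Pi},
 \]
 where $\Pi=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By \eqref{eq:abel}, $\|Q_n\|\le C\delta/M$.

 The terms of \eqref{eq:approx} with $|n|<M$ vanish. For $M\le|n|<R$, we have $|q_n(e^{in\xi}-1)|\le|\xi|$, and hence
 \[
  (I+P_n)(I+Q_n)-(I+Q_{n+1})\,e^{\gamma q_n\Pi}
  =O\Bigl(\delta|\xi|+\frac{\delta^2}{|n|M}\Bigr).
 \]
 Since $q_n$ is odd, both $|\lambda_n|$ and $|\lambda_{n+1}|$ are at most $1+\log(R/|n|)$. Recall that $2\gamma\le1/2$ and $R\le M^2+1$. The sum in \eqref{eq:approx} over the inner range is therefore at most
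 \[
  C\sum_{n=M}^{R-1}\Bigl(\frac Rn\Bigr)^{1/2}\Bigl(\delta|\xi|+\frac{\delta^2}{nM}\Bigr)
  \le C\delta R|\xi|+C\delta^2R^{1/2}M^{-3/2}\le C\delta .
 \]
 As $S_{-R+1}=I$, we conclude that
 \begin{equation}\label{eq:inner}
  Y_{n,-R+1}=(I+O(\delta))\,e^{\gamma\lambda_n\Pi}\,(I+O(\delta)),\qquad -R<n\le R .
 \end{equation}
 Oddness also gives $\lambda_R=0$. So the full inner product is $I+O(\delta)$, and together with the outer ranges this proves (a).

 If $|\xi|\le1/N$, then $R=N+1$ and $|\lambda_0|=\sum_{j=M}^N1/j\ge\log M$. So (c) follows from \eqref{eq:inner} with $n=0$.

 For (d), the factor $\Psi(w_n)$ has norm at most $1+C\delta|q_n|$, and its first two derivatives in $s$ have norm at most $C\delta|q_n|$. Let $\rho=C\delta\sum_n|q_n|=O(\delta\log M)$. By the product rule, both derivatives of $T$ are bounded by $(\rho+\rho^2)e^\rho\le e^{3\rho}$. This is at most $M$ for small $\delta$.
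\end{proof}

\subsection{Switching a block on and off}\label{sub:slow}

We will need about $N$ frequencies, so an error $O(\delta)$ for each of them is too large. Varying the amplitude slowly removes it.

A matrix $T=\left(\begin{smallmatrix}\alpha&\beta\\\bar\beta&\bar\alpha\end{smallmatrix}\right)\in SU(1,1)$ is elliptic exactly when $|\beta|<|\im\alpha|$. Its fixed point in the disc is then
\[
 \zeta(T)=\frac{i\varrho}{1+\sqrt{1-|\varrho|^2}},\qquad \varrho=\frac\beta{\im\alpha}.
\]
Consequently, if $\sin\phi\neq0$ and $\|T-D_\phi\|\le\frac13|\sin\phi|$, then $T$ is elliptic and
\begin{equation}\label{eq:fixed}
 d(\zeta(T),0)\le C\,\frac{\|T-D_\phi\|}{|\sin\phi|}.
\end{equation}

Let
\[
 K'=\{E\in K:\ |\sin\ell\kappa|\ge\sqrt\delta\}.
\]
By \eqref{eq:measure}, $|K\setminus K'|\le C\sqrt\delta$. We take $\delta$ so small that the bound in Lemma~\ref{lem:block}(a) is at most $\frac13\sqrt\delta$.

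Fix a smooth function $s:[0,1]\to[0,1]$ with $s(0)=s(1)=0$ and $s=1$ on $[\frac13,\frac23]$. Put $J=M^5$. The \emph{train} with frequency $\theta$ consists of $J$ consecutive blocks with this frequency and amplitudes $s(j/J)$, $0\le j<J$. Write $T(\tau)$ for the matrix of the block with amplitude $s(\tau)$, and put $T_j=T(j/J)$ for $0\le j\le J$.

\begin{lemma}\label{lem:train}
 Let $M$ be large in terms of $\delta$, and let $E\in K'$. The points $z_j=T_{j-1}\cdots T_0\cdot0$ of the disc satisfy
 \[
  d(z_j,0)\le C\sqrt\delta\quad(0\le j\le J),\qquad d(z_J,0)\le C_\delta M^{-3}.
 \]
\end{lemma}

\begin{proof}
 All $T(\tau)$ lie in a compact set of elliptic matrices that depends only on $\delta$. For elliptic $T$ with fixed point $\zeta$, let
 \[
  h(T)=\frac1{\sqrt{1-|\zeta|^2}}\begin{pmatrix}1&\zeta\\\bar\zeta&1\end{pmatrix}.
 \]
 This matrix depends smoothly on $T$ and maps $0$ to $\zeta$. If $T'$ is close to $T$, then $h(T')^{-1}Th(T)$ is elliptic. Its fixed point is a smooth function of $(T,T')$ that vanishes for $T'=T$.

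 Let $y(\tau,\tau')$ be the value of this function at $(T(\tau),T(\tau'))$. By Lemma~\ref{lem:block}(d), it is defined for $|\tau-\tau'|\le1/J$. Its first derivatives are bounded by $C_\delta M$ and its second derivatives by $C_\delta M^2$. Since
 \[
  y(\tau,\tau+1/J)=\int_0^{1/J}\partial_2y(\tau,\tau+r)\,dr,
 \]
 the points $y_j=y(j/J,(j+1)/J)$ satisfy
 \[
  |y_j|\le C_\delta M/J,\qquad|y_{j+1}-y_j|\le C_\delta M^2/J^2 .
 \]

 Put $z_j'=h(T_j)^{-1}z_j$. As $T_0=D_{\ell\kappa}$, we have $z_0'=0$. The isometry $h(T_{j+1})^{-1}T_jh(T_j)$ fixes $y_j$ and maps $z_j'$ to $z_{j+1}'$. So $d(z_{j+1}',y_j)=d(z_j',y_j)$, and the triangle inequality gives
 \[
  d(z_j,\zeta(T_j))=d(z_j',0)\le C_\delta M^2/J=C_\delta M^{-3}.
 \]
 It remains to note that $d(\zeta(T_j),0)\le C\sqrt\delta$ by \eqref{eq:fixed}, and that $\zeta(T_J)=0$.
\end{proof}

\subsection{Construction of $\hat V$ and properties (i) and (ii)}\label{sub:assemble}

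The number $\delta$ is fixed first, small in terms of $\eps$ and the constants $C$. Then $t$ is taken large, and $M=\lfloor t^{1/10}\rfloor$.

Choose a set $\Theta\subseteq\kappa(K)$ with at most $CN$ elements such that every point of $\kappa(K)$ is within $1/(2N)$ of $\Theta$. Place the trains with frequencies $\theta\in\Theta$ one after another. For $E\in K'$, each train moves $0$ by at most $C_\delta M^{-3}$. These maps are isometries, so any product of the trains, each used at most once, moves $0$ by at most $C_\delta/M$. In particular, the product of all of them is within $C_\delta/M$ of $D_{\phi(E)}$, where $\phi(E)$ is the argument of its upper left entry.

We append $r$ unperturbed cells to make this product elliptic for most energies. For integers $0\le r\le M^{1/4}$, let
\[
 \mathcal B_r=\{E\in K':\ |\sin(\phi(E)+r\kappa(E))|<M^{-1/2}\}.
\]
If $r<r'$, then $|\sin(r'-r)\kappa|<2M^{-1/2}$ on $\mathcal B_r\cap\mathcal B_{r'}$. By \eqref{eq:measure},
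\[
 \sum_r|\mathcal B_r|\le|K|+\sum_{r<r'}|\mathcal B_r\cap\mathcal B_{r'}|\le C .
\]
So we can fix $r$ with $|\mathcal B_r|\le CM^{-1/4}$.

Repeat the sequence of coefficients formed by the trains and these $r$ zeros periodically, starting at the index $0$. Call the result $(\hat w_n)_{n\in\Z}$, and define
\[
 \hat V=V+\sum_{n\in\Z}\hat w_n\,\chi(\cdot-np),\qquad G=K'\setminus\mathcal B_r .
\]
The potential $\hat V$ has period
\[
 \hat p=p\,(\#\Theta\cdot J\ell+r)\le CM^9\le t/2 .
\]
Since $|\hat w_n|\le2\delta/M$, property (i) holds for large $t$. Also $|K\setminus G|\le C\sqrt\delta$ for large $t$. Together with \eqref{eq:K}, this gives (ii).

\subsection{Verifying (iii) and (iv)}

Let $E\in G$. By \eqref{eq:fixed}, the matrix $A_{\hat V}(E;\hat p,0)$ is elliptic, so $f_x^{\hat V}(E)>0$ for all $x$. Write $\hat m_x\in\HH$ for the fixed points belonging to $\hat V$, and $m_x$ for those belonging to $V$. The same inequality gives $d(\hat m_0,m_0)\le C_\delta M^{-1/2}$.

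The completed trains within a period contribute a displacement of at most $C_\delta/M$, and a partial train is controlled by Lemma~\ref{lem:train}. Hence, for large $t$,
\begin{equation}\label{eq:close}
 d(\hat m_y,m_y)\le C\sqrt\delta
\end{equation}
whenever $y$ is the left endpoint of a block or of an appended cell.

\begin{proof}[Proof of (iii)]
 Fix $x$. If $x$ lies in a block with frequency $\theta$, let $G_x$ be the set of $E\in G$ with $|\xi(\theta,E)|>1/M$. Otherwise let $G_x=G$. By \eqref{eq:measure}, $|G\setminus G_x|\le C/M$. Thus $|K\setminus G_x|\le C\sqrt\delta$ for large $t$.

 For $E\in G_x$, Lemma~\ref{lem:block}(b) extends \eqref{eq:close} to the left endpoint of the cell containing $x$. Inside a cell, the transfer matrices of $V$ and $\hat V$ are bounded and differ by $O(\delta)$. So $d(\hat m_x,m_x)\le C\sqrt\delta$, and \eqref{eq:density} yields
 \[
  f_x^{\hat V}\ge e^{-C\sqrt\delta}f_x^V\quad\text{on }G_x .
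 \]
 Since $f_x^V\le C$ on $K$, we obtain from \eqref{eq:K} that
 \[
  \int(f_x^V-f_x^{\hat V})_+\,d\nu\le\frac\eps8+C\sqrt\delta .
 \]
 Finally,
 \[
  \int|f_x^{\hat V}-f_x^V|\,d\nu
  =2\int(f_x^V-f_x^{\hat V})_+\,d\nu+\im F_x^{\hat V}(i)-\im F_x^V(i).
 \]
 By \eqref{eq:Fcont}, the last difference tends to zero as $t\to\infty$, uniformly in $x$. So (iii) holds for small $\delta$ and large $t$.
\end{proof}

\begin{proof}[Proof of (iv)]
 Let $E\in G$, and let $u$ be a nonzero real solution. Choose $\theta\in\Theta$ with $|\xi(\theta,E)|\le1/N$. An interval of length $t\ge2\hat p$ contains a whole train with this frequency. It therefore contains two consecutive blocks with frequency $\theta$ and amplitude $1$. Let $y$ be the left endpoint of the first one.

 By \eqref{eq:normdist}, \eqref{eq:density} and \eqref{eq:close},
 \[
  \|A_{\hat V}(E;y,x)\|^2\le e^{d(\hat m_x,i)+d(\hat m_y,i)}\le Cf_x^{\hat V}(E).
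 \]
 Hence $v=BU(y)$ satisfies $|v|\ge C^{-1}f_x^{\hat V}(E)^{-1/2}|U(x)|$.

 Let $T$ be the common matrix of the two blocks. The two entries of $v$ are complex conjugates, so $|\det(v,D_{\ell\kappa}v)|=|\sin\ell\kappa|\,|v|^2$. By Lemma~\ref{lem:block}(a),
 \[
  |\det(v,Tv)|\ge\tfrac23\sqrt\delta\,|v|^2,\qquad|Tv|\le2|v| .
 \]
 By Cramer's rule, every unit vector is a combination of $v$ and $Tv$ with coefficients of modulus at most $3/(\sqrt\delta\,|v|)$. With Lemma~\ref{lem:block}(c), this gives
 \[
  \max\bigl(|T_{0,-N}v|,\,|T_{0,-N}Tv|\bigr)
  \ge\frac{\sqrt\delta}6\,\|T_{0,-N}\|\,|v|
  \ge\frac{\sqrt\delta}{12}\,M^{b_0\delta}\,|v| .
 \]
 The two vectors on the left are the values of $BU$ at $y+Np$ and $y+(\ell+N)p$. Since $M=\lfloor t^{1/10}\rfloor$, property (iv) holds with $c=b_0\delta/11$ for all large $t$.
\end{proof}

This completes the proof of Proposition~\ref{prop:step}.

\section{Proof of Theorem~\ref{thm:upper}}

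We use the fact that a reflectionless potential gives rise to Herglotz functions with argument $\pi/2$ on $Z$; compare \cite{craig,pr}. In this section, $C$ depends only on $E$ and $\|V\|_\infty$. For $0<\eps<1$, put
\[
 \mathcal I(\eps)=\frac12\int_\eps^1\int_{\R\setminus Z}\frac{d\lambda\,dr}{(\lambda-E)^2+r^2}.
\]
Since $E$ is a density point of $Z$, the Poisson integral of the indicator of $\R\setminus Z$ tends to $0$ at $E+ir$ as $r\to0$. So the inner integral is $o(1/r)$, and
\begin{equation}\label{eq:I}
 \mathcal I(\eps)=o(\log(1/\eps))\quad\text{as }\eps\to0.
\end{equation}

\begin{lemma}\label{lem:m}
 For all $x$, we have $d(m_x(E+i\eps),i)\le\mathcal I(\eps)+C$.
\end{lemma}

\begin{proof}
 Let $\rho$ be the left side. Choose $O\in SO(2)$ with $O\cdot m_x(E+i\eps)=ie^\rho$. The function
 \[
  F=O\cdot m_x-O\cdot\tilde m_x
 \]
 maps $\HH$ holomorphically into $\HH$. We have $|F(E+i\eps)|\ge e^\rho$. Also $|F(E+i)|\le C$, by the compactness statement before \eqref{eq:Fcont}.

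 The boundary values of $F$ are finite and nonzero almost everywhere, and they are purely imaginary almost everywhere on $Z$. So $\arg F-\pi/2$ is the Poisson integral of a function that vanishes on $Z$ and is bounded by $\pi/2$. At height $r$, the horizontal derivative of the Poisson kernel is at most $1/r$ times the kernel. The Cauchy--Riemann equations now give
 \[
  \bigl|\partial_r\log|F(E+ir)|\bigr|\le\frac12\int_{\R\setminus Z}\frac{d\lambda}{(\lambda-E)^2+r^2}.
 \]
 Integrating from $\eps$ to $1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
 Write $m_x=m_x(E+i\eps)$ and $Q=e^{\mathcal I(\eps)+C}$. By Lemma~\ref{lem:m}, $\im m_x\ge1/Q$ for all $x$. By \eqref{eq:I}, $\eps Q\le1/2$ for small $\eps$. We claim that
 \begin{equation}\label{eq:drift}
  d(A_V(E;y,x)m_x,m_y)\le2\eps Q\,|y-x| .
 \end{equation}

 If $\X=\Z$, then
 \[
  m_{x+1}=E+i\eps-V(x)-1/m_x=A_V(E;x+1,x)m_x+i\eps .
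 \]
 Each step therefore contributes at most $-\log(1-\eps Q)\le2\eps Q$. If $\X=\R$, then $\partial_xm_x=V-E-i\eps-m_x^2$. This differs by $-i\eps$ from the Riccati equation at the energy $E$. So the curve $x\mapsto A_V(E;y,x)m_x$ has hyperbolic speed $\eps/\im m_x\le\eps Q$. This proves \eqref{eq:drift}.

 Combining \eqref{eq:normdist}, Lemma~\ref{lem:m} and \eqref{eq:drift}, we get
 \[
  \log\|A_V(E;y,x)\|\le\log Q+\eps Q\,|y-x| .
 \]
 For $|y-x|\le t$, take $\eps=t^{-2}$. Then $Q=t^{o(1)}$ by \eqref{eq:I}, so the right side is $o(\log t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av} A. Avila, \emph{On the Kotani--Last and Schr\"odinger conjectures}, J. Amer. Math. Soc. \textbf{28} (2015), 579--616.

\bibitem{afk} A. Avila, B. Fayad, R. Krikorian, \emph{A KAM scheme for $SL(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal. \textbf{21} (2011), 1001--1019.

\bibitem{as} J. Avron, B. Simon, \emph{Almost periodic Schr\"odinger operators I. Limit periodic potentials}, Comm. Math. Phys. \textbf{82} (1981), 101--120.

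\bibitem{bjlp} L. Bruneau, V. Jak\v si\'c, Y. Last, C.-A. Pillet, \emph{What is the absolutely continuous spectrum?}, arXiv:1602.01893.

\bibitem{craig} W. Craig, \emph{The trace formula for Schr\"odinger operators on the line}, Comm. Math. Phys. \textbf{126} (1989), 379--407.

\bibitem{dam} D. Damanik, \emph{Schr\"odinger operators with dynamically defined potentials}, Ergodic Theory Dynam. Systems \textbf{37} (2017), 1681--1764.

\bibitem{ds} P. Deift, B. Simon, \emph{Almost periodic Schr\"odinger operators III. The absolutely continuous spectrum in one dimension}, Comm. Math. Phys. \textbf{90} (1983), 389--411.

\bibitem{fk} B. Fayad, R. Krikorian, \emph{Rigidity results for quasiperiodic $SL(2,\R)$-cocycles}, J. Mod. Dyn. \textbf{3} (2009), no.~4.

\bibitem{gk} Z. Gan, H. Kr\"uger, \emph{Discontinuity of the Lyapunov exponent}, arXiv preprint, 2010.

\bibitem{hl} W. A. Harris, D. A. Lutz, \emph{Asymptotic integration of adiabatic oscillators}, J. Math. Anal. Appl. \textbf{51} (1975), 76--93.

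\bibitem{kot} S. Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{mmg} V. P. Maslov, S. A. Molchanov, A. Ya. Gordon, \emph{Behavior of generalized eigenfunctions at infinity and the Schr\"odinger conjecture}, Russian J. Math. Phys. \textbf{1} (1993), 71--104.

\bibitem{nab} S. N. Naboko, \emph{Dense point spectra of Schr\"odinger and Dirac operators}, Theoret. and Math. Phys. \textbf{68} (1986), 646--653.

\bibitem{vnw} J. von Neumann, E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. \textbf{30} (1929), 465--467.

\bibitem{pr} A. Poltoratski, C. Remling, \emph{Reflectionless Herglotz functions and Jacobi matrices}, Comm. Math. Phys. \textbf{288} (2009), 1007--1021.

\bibitem{rem1} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators}, Math. Phys. Anal. Geom. \textbf{10} (2007), 359--373.

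\bibitem{rem2} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. \textbf{174} (2011), 125--171.

\bibitem{sim} B. Simon, \emph{Kotani theory for one dimensional stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{89} (1983), 227--234.

\bibitem{te1} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Amer. Math. Soc., 2000.

\bibitem{te2} G. Teschl, \emph{Mathematical Methods in Quantum Mechanics}, 2nd ed., Amer. Math. Soc., 2014.

\end{thebibliography}

\end{document}
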